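\documentclass[a4paper,12pt]{article}

\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,urlcolor=blue,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\half}{\frac12}
\newcommand{\eps}{\varepsilon}
\newcommand{\vk}{\varkappa}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rk}[thm]{Remark}

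\title{The Benjamin-Ono hierarchy on the torus and on the line: sharp well-posedness thresholds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Cauchy problem for all the equations of the Benjamin-Ono hierarchy, among them the third order equation
\[
\partial_tu=\partial_x\Big(-\partial_{xx}u-\frac32uH\partial_xu-\frac32H(u\partial_xu)+u^3\Big).
\]
On the torus as well as on the line, we prove that the flow map of each equation at a time $t\neq0$ extends continuously to $H^s$ if and only if $s>-\half$. It also extends to a logarithmic refinement of $H^{-1/2}$. On the torus, the moments $\la L_u^k1|1\ra$ of the Lax operator form a second family of Hamiltonians. We prove that their threshold is $s=\frac k2-2$ for every $k\geq4$, as conjectured by Gassot. The threshold $s=0$ previously stated for the third order equation belongs to this second family.
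\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the Cauchy problem for the third order Benjamin-Ono equation
\begin{equation}\label{eq:bo4}
\partial_tu=\partial_x\Big(-\partial_{xx}u-\frac32uH\partial_xu-\frac32H(u\partial_xu)+u^3\Big)
\end{equation}
and for the whole hierarchy that contains it. The unknown is real valued and $x\in\X$, where $\X$ is the torus $\T=\R/2\pi\Z$ or the line $\R$. The symbol $\int$ stands for $\frac1{2\pi}\int_0^{2\pi}dx$ or $\int_\R dx$, and
\[
\la f|g\ra=\int f\bar g,\qquad \widehat f(\xi)=\int fe^{-i\xi x},\qquad D=-i\partial_x .
\]
The Hilbert transform $H$ and the Szeg\H{o} projector $\Pi$ are the Fourier multipliers $-i\operatorname{sgn}\xi$ and $\mathbf 1_{\xi\geq0}$. The space $H^s$ is the Fourier $L^2$ space with weight $(1+|\xi|)^{2s}$, and $H^\infty=\bigcap_sH^s$. We denote by $\cX=H^{-1/2,\sqrt{\log}}$ the space with weight $\log(2+|\xi|)/(1+|\xi|)$, so that $H^s\subset\cX\subset H^{-1/2}$ for $s>-\half$. The subscripts $r$, $+$ and $0$ indicate real values, frequencies in $[0,\infty)$, and zero mean.

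\subsection{The hierarchy and its integrability}

The Benjamin-Ono equation $\partial_tu=\partial_x(|D|u-u^2)$ models internal waves in deep water \cite{Benjamin,Ono}. Its classical conservation laws \cite{Nakamura,BockKruskal,Matsuno} can be generated as follows. For $u\in H^\infty_r(\X)$, let $q=\sum_{j\geq1}\eps^jq_j$ be the formal solution of Nakamura's equation
\begin{equation}\label{eq:nakamura}
\eps D\Pi q+1-e^{-q}=\eps u,
\qquad\text{and set}\qquad
\sum_{k\geq2}(-\eps)^k\cE_k(u)=\int(e^{-q}-1+q).
\end{equation}
The first terms are $\cE_2=\half\int u^2$, $\cE_3=\int\half u|D|u-\frac13u^3$ and
\begin{equation}\label{eq:E4}
\cE_4(u)=\int\half(\partial_xu)^2-\frac34u^2H\partial_xu+\frac14u^4 .
\end{equation}
The Benjamin-Ono hierarchy consists of the equations
\begin{equation}\label{eq:bok}
\partial_tu=\partial_x\nabla\cE_k(u).
\end{equation}
The case $k=3$ is the Benjamin-Ono equation and the case $k=4$ is \eqref{eq:bo4}. Since $\cE_k$ is homogeneous of degree $k$ in $(u,D)$, equation \eqref{eq:bok} is invariant under
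\begin{equation}\label{eq:scaling}
u(t,x)\mapsto\mu u(\mu^{k-1}t,\mu x),
\end{equation}
for $\mu>0$ on the line and for positive integers $\mu$ on the torus. The critical Sobolev exponent is therefore $-\half$.

All these equations share the Lax operator
\[
L_u=D-T_u,\qquad T_uf=\Pi(uf),
\]
acting on $L^2_+(\X)$. On the line, one has
\begin{equation}\label{eq:Eline}
\cE_k(u)=\la L_u^{k-2}\Pi u|\Pi u\ra .
\end{equation}
On the torus, the corresponding quantities are the moments $\cH_k(u)=\la L_u^k1|1\ra$, used in \cite{NazarovSklyanin,GK,Gassot}. They differ from the $\cE_k$. With $\cE_1=-\int u$, the two families are related by
\begin{equation}\label{eq:exp}
\sum_{k\geq0}(-\eps)^k\cH_k=\exp\Big(\sum_{k\geq1}(-\eps)^k\cE_k\Big).
\end{equation}
For functions with zero mean, this gives $\cH_2=\cE_2$, $\cH_3=\cE_3$, but $\cH_4=\cE_4+\half\cE_2^2$. Formulas \eqref{eq:E4}, \eqref{eq:Eline} and \eqref{eq:exp} are checked in the Appendices. See \cite{KLV} for a general comparison of the known constructions of conservation laws.

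\subsection{Main results}

Our first result gives the exact range of well-posedness for every equation of the hierarchy, in both geometries.

\begin{thm}\label{thm:main}
Let $k\geq3$ and $\X\in\{\T,\R\}$. For every $u_0\in H^\infty_r(\X)$, equation \eqref{eq:bok} has a unique solution $t\mapsto\cS^tu_0$ in $C^1(\R,H^\infty_r(\X))$ with initial value $u_0$.
\begin{enumerate}
\item[(i)] Let $Y=H^s$ with $s>-\half$, or $Y=\cX$. Then $(t,u_0)\mapsto\cS^tu_0$ extends to a continuous map from $\R\times Y_r(\X)$ to $Y_r(\X)$.
\item[(ii)] If $s\leq-\half$ and $t\neq0$, then $\cS^t$ has no continuous extension from $H^s_r(\X)$ to itself.
\end{enumerate}
\end{thm}

\begin{rk}
As in \cite{GKT,KLV,Gassot}, rough solutions are defined as limits of smooth ones. We do not address uniqueness among weak solutions.
\end{rk}

On the torus, Tanaka \cite{Tanaka3} proved that \eqref{eq:bo4} is globally well-posed in $H^s$ for $s\geq3$, and Gassot \cite{Gassot} reached $H^s_{r,0}$ for all $s\geq0$. On the line, the regularity required for \eqref{eq:bo4} was lowered to $H^4$ by Feng and Han \cite{FengHan}, to $H^2$ by Linares, Pilod and Ponce \cite{LPP}, to $H^1$ by Molinet and Pilod \cite{MolinetPilod}, and to $L^2$ by Wan \cite{Wan}. For $k=5$, Tanaka \cite{Tanaka4} obtained local well-posedness for $s>\frac72$ and global well-posedness for $s\geq4$. For general $k$ on the line, G\'erard and He \cite{GerardHe} proved an explicit formula for solutions that are assumed to exist in $H^s$, $s>k-\frac32$, and left its extension to rougher data open.

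For $k=3$, the range $s>-\half$ is due to G\'erard, Kappeler and Topalov \cite{GKT} on the torus and to Killip, Laurens and Vi\c{s}an \cite{KLV} on the line. Ill-posedness was known for $s\leq-\half$ on the torus \cite{GKT} and for $s<-\half$ on the line \cite{BiagioniLinares}. G\'erard and Topalov \cite{GerardTopalov} proved well-posedness in $\cX(\T)$ and asked about $\cX(\R)$. To our knowledge, the statements about $\cX(\R)$ and $H^{-1/2}(\R)$ in Theorem \ref{thm:main} are new even for $k=3$.

\begin{rk}\label{rk:gassot}
It is stated in \cite{Gassot} that the flow of \eqref{eq:bo4} does not extend to $H^s_{r,0}(\T)$ for $-\half<s<0$, and that it is not weakly sequentially continuous on $L^2_{r,0}(\T)$. This conflicts with Theorem \ref{thm:main} and Corollary \ref{cor:weak}. The reason is that the proofs in \cite{Gassot} use the frequencies of $\cH_4$, whereas the Hamiltonian of \eqref{eq:bo4} is $\cE_4$. The flow of $\cH_4$ solves \eqref{eq:bo4} with the additional term $\half\|u\|_{L^2}^2\partial_xu$, and this term causes both phenomena. The two statements hold for that flow, but not for \eqref{eq:bo4}. An elementary check of the frequencies is given in Appendix \ref{app:four}. The classification and the stability of traveling waves in \cite{Gassot} are unaffected, because the two flows differ by a translation.
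\end{rk}

Our second result concerns the flow $\widetilde\cS^t$ of the equation $\partial_tu=\partial_x\nabla\cH_k(u)$ on $H^\infty_{r,0}(\T)$. Gassot conjectured that its threshold is $\frac k2-2$, and supported this by counting the powers in the frequencies \cite[Remark A.1]{Gassot}. We prove the conjecture. Finite gap potentials, defined in Section \ref{sec:torus}, are dense in every $H^s_{r,0}(\T)$.

\begin{thm}\label{thm:moments}
Let $k\geq4$. If $s\geq\frac k2-2$, then $(t,u_0)\mapsto\widetilde\cS^tu_0$ extends to a continuous map from $\R\times H^s_{r,0}(\T)$ to $H^s_{r,0}(\T)$. If $s<\frac k2-2$ and $t\neq0$, then $\widetilde\cS^t$ is discontinuous from the $H^s$ topology to $\cD'(\T)$ at every nonzero finite gap potential.
\end{thm}

On the torus we follow \cite{GKT,Gassot} and work in Birkhoff coordinates. The main point is that the $n$-th frequency of $\cE_k$ depends only on the first $n$ eigenvalues of $L_u$.

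On the line we use the regularized flows and the Lax pair of \cite{KLV}, together with the operators in G\'erard's explicit formula \cite{Gerard}. Explicit formulas have served to prove well-posedness for the Calogero-Moser and half-wave maps equations \cite{KLV2,GerardLenzmann}, where the difficulty is to rule out a loss of mass in the limit. Here we prove that the unitary operators attached to the Lax pair converge strongly. Their compactness follows from Rellich's theorem in the Fourier variable, and their limit is identified by a mollifier argument in the manner of Friedrichs. The nonlinearity is never estimated at low regularity, so the order of the equation plays no role.

\paragraph{Plan of the paper} Section \ref{sec:torus} treats the torus and contains the proof of Theorem \ref{thm:moments}. Section \ref{sec:line} treats the line. In Appendix \ref{app:gen} we relate the Hamiltonians to the Lax operator, and in Appendix \ref{app:four} we compute $\cE_4$.

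\section{Well-posedness threshold on the torus}\label{sec:torus}

We first state the results of G\'erard and Kappeler \cite{GK} that we need. Let $u\in L^2_r(\T)$ and let $S$ be the multiplication by $e^{ix}$ on $L^2_+$. The spectrum of $L_u$ consists of simple eigenvalues $\lambda_0<\lambda_1<\cdots$, which depend continuously on $u$. The gaps $\gamma_n=\lambda_n-\lambda_{n-1}-1$ are nonnegative and summable, and
\begin{equation}\label{eq:product}
\lambda_n=n-\int u-\sum_{p>n}\gamma_p,\qquad
\cF_\kappa:=\la(L_u+\kappa)^{-1}1|1\ra=\frac1{\lambda_0+\kappa}\prod_{n\geq1}\frac{\lambda_{n-1}+1+\kappa}{\lambda_n+\kappa}.
\end{equation}
There is an orthonormal basis of eigenfunctions $f_n$ with $\la1|f_0\ra>0$ and $\la f_{n+1}|Sf_n\ra>0$. Moreover,
\begin{equation}\label{eq:shift}
S^*L_uS=L_u+1,\qquad(\lambda_p-\lambda_n-1)\la f_p|Sf_n\ra=-\la f_p|1\ra\la u|Sf_n\ra .
\end{equation}
For $n\geq1$, the Birkhoff coordinate $\zeta_n$ is a positive multiple of $\la1|f_n\ra$, and $|\zeta_n|^2=\gamma_n$. It is unchanged when a constant is added to $u$. One has $\nabla\zeta_n\in H^1$ and $\{\gamma_p,\zeta_n\}=i\delta_{pn}\zeta_n$, where $\{F_1,F_2\}=\int(\partial_x\nabla F_1)\nabla F_2$.

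For every $s>-\half$, the Birkhoff map $\Phi:u\mapsto(\zeta_n)_{n\geq1}$ is a real analytic diffeomorphism from $H^s_{r,0}(\T)$ onto the space $\{\sum n^{1+2s}|\zeta_n|^2<\infty\}$, see \cite{GKT} and \cite[Theorem 1.1]{GKT2}. It extends to a homeomorphism from $\cX_{r,0}(\T)$ onto $\{\sum\log(n+1)|\zeta_n|^2<\infty\}$, see \cite[Theorem 1.1]{GerardTopalov}. A potential is called finite gap if $\Phi(u)$ has finite support. Such potentials are smooth.

\subsection{Well-posedness in \texorpdfstring{$H^s_r(\T)$, $s>-\half$}{Hs, s>-1/2}}

For $k\geq2$, set
\begin{equation}\label{eq:omega}
\Omega_k(\lambda)=(\lambda+1)^{k-1}-\lambda^{k-1},\qquad
\omega^{(k)}_n=\sum_{p=0}^{n-1}\Omega_k(\lambda_p).
\end{equation}

\begin{prop}\label{prop:WPtorus}
For $u_0\in H^\infty_r(\T)$, equation \eqref{eq:bok} has a unique solution in $C^1(\R,H^\infty_r)$. It is given by
\begin{equation}\label{eq:flowtorus}
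\int u(t)=\int u_0,\qquad\zeta_n(u(t))=\zeta_n(u_0)e^{it\omega_n^{(k)}(u_0)}.
\end{equation}
For $Y$ as in Theorem \ref{thm:main}, this formula defines a continuous map $\R\times Y_r\to Y_r$.
\end{prop}

The proof rests on the following computation.

\begin{lem}\label{lem:freq}
On $H^\infty_r(\T)$, one has $\{\cE_k,\zeta_n\}=i\omega_n^{(k)}\zeta_n$.
\end{lem}

\begin{proof}
For large $\kappa$, formula \eqref{eq:product} expresses $\log\cF_\kappa$ as a $C^1$ function of the mean and of $(\gamma_p)\in\ell^1$. The derivative $\partial\lambda_p/\partial\gamma_n$ equals $-1$ if $p<n$ and $0$ otherwise. Since $\partial_x\nabla\zeta_n\in L^2$, the chain rule gives
\[
\{\log(\kappa\cF_\kappa),\zeta_n\}=i\zeta_n\sum_{p=0}^{n-1}\Big(\frac1{\lambda_p+\kappa}-\frac1{\lambda_p+1+\kappa}\Big).
\]
As $\kappa\to\infty$, the vector $\kappa(L_u+\kappa)^{-1}1$ has the asymptotic expansion $\sum_j(-\kappa)^{-j}L_u^j1$ in every Sobolev space. Since $\nabla\cF_\kappa=|(L_u+\kappa)^{-1}1|^2$, the expansion $\kappa\cF_\kappa\sim\sum_k(-\kappa)^{-k}\cH_k$ also holds for the gradients. By \eqref{eq:exp}, we get $\nabla\log(\kappa\cF_\kappa)\sim\sum_k(-\kappa)^{-k}\nabla\cE_k$. We conclude by identifying the coefficients of $(-\kappa)^{-k}$.
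\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:WPtorus}]
A smooth solution has constant mean and satisfies $\partial_t\zeta_n=i\omega^{(k)}_n\zeta_n$. Its gaps, and hence its frequencies, are constant. This gives \eqref{eq:flowtorus} and uniqueness.

Conversely, $\omega_n^{(k)}=O(n^{k-1})$, so \eqref{eq:flowtorus} defines a curve in $C^1(\R,H^\infty_r)$. By Lemma \ref{lem:freq}, the functions $\partial_tu$ and $\partial_x\nabla\cE_k(u)$, which have zero mean, have the same image under $d\Phi$. They are therefore equal.

By \eqref{eq:product} and \eqref{eq:omega}, each $\omega_n^{(k)}$ is a continuous function of the mean and of $\zeta\in\ell^2$. Suppose that $t_j\to t$ and $u_j\to u$ in $Y_r$, and write $\zeta^j,\omega^j,\zeta,\omega$ for the coordinates and frequencies. In the sequence space corresponding to $Y$,
\[
\|\zeta^je^{it_j\omega^j}-\zeta e^{it\omega}\|\leq\|\zeta^j-\zeta\|+\|\zeta(e^{it_j\omega^j}-e^{it\omega})\| .
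\]
The last term tends to zero by dominated convergence. It remains to apply $\Phi^{-1}$.
\end{proof}

\begin{cor}\label{cor:weak}
The map $\cS^t$ is weakly sequentially continuous on $L^2_r(\T)$.
\end{cor}

\begin{proof}
A weakly convergent sequence converges in $H^{-1/4}$, and so does its image. The image is bounded in $L^2$ because $\cE_2$ is conserved.
\end{proof}

\subsection{Ill-posedness in \texorpdfstring{$H^s_r(\T)$, $s\leq-\half$}{Hs, s<=-1/2}}

The next proposition implies Theorem \ref{thm:main}(ii) on the torus.

\begin{prop}\label{prop:IPtorus}
Let $k\geq3$ and $t\neq0$. There are $u,u_N\in H^\infty_{r,0}(\T)$ such that $u_N\to u$ in $H^{-1/2}$, but $\cS^tu_N$ does not tend to $\cS^tu$ in $\cD'(\T)$.
\end{prop}

As in \cite{GKT}, we use small potentials with a negative eigenvalue, and we follow the first Fourier coefficient of the solution. The first lemma will also be needed on the line.

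\begin{lem}\label{lem:small}
Let $\X\in\{\T,\R\}$ and $\eta>0$. There is a real function $v$ with $\|v\|_{\dot H^{-1/2}}\leq\eta$ and $\inf\operatorname{spec}L_v<-1$. One can take a trigonometric polynomial with zero mean on $\T$, and a Schwartz function on $\R$.
\end{lem}

\begin{proof}
Let $\widehat f(\xi)=\xi^{-1}\mathbf 1_{[1,M]}(\xi)$ with $M$ large. Then $\|f\|_{L^2}\leq C$ and $\la Df|f\ra\leq C\log M$. For $1\leq\xi\leq M/2$, the frequencies in $[1,\xi]$ contribute at least $c\,\xi^{-1}\log\xi$ to the convolution defining $\widehat{|f|^2}(\xi)$. Hence $\||f|^2\|_{\dot H^{1/2}}\geq c(\log M)^{3/2}$. By duality and density, there is $v$ of the required type with $\|v\|_{\dot H^{-1/2}}\leq\eta$ and $\int v|f|^2\geq\half c\eta(\log M)^{3/2}$. Then $\la L_vf|f\ra\to-\infty$ as $M\to\infty$.
\end{proof}

\begin{lem}\label{lem:first}
Let $u\in H^\infty_r(\T)$ and $a_n=\la f_n|Sf_n\ra$. Then
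\[
\widehat{\cS^tu}(1)=\sum_{n\geq0}a_ne^{it\Omega_k(\lambda_n)},\qquad
|a_n|^2=\prod_{p\neq n}\Big(1-\frac1{(\lambda_p-\lambda_n)^2}\Big).
\]
In particular, $|a_n|\leq\gamma_n+\gamma_{n+1}$ for $n\geq1$.
\end{lem}

\begin{proof}
Let $b_n=\la u|Sf_n\ra$. By \eqref{eq:shift} with $p=n$, we have $a_n=b_n\la f_n|1\ra$. Expanding $1$ in the basis $(f_n)$ gives $\widehat u(1)=\la u|S1\ra=\sum a_n$.

The Schur complement formula for the splitting $L^2_+=\C1\oplus SL^2_+$, together with \eqref{eq:shift}, gives
\[
\frac1{\cF_\kappa}=\kappa-\int u-\sum_{n\geq0}\frac{|b_n|^2}{\lambda_n+1+\kappa}.
\]
We also have $\cF_\kappa=\sum|\la1|f_n\ra|^2/(\lambda_n+\kappa)$. Therefore $|a_n|^2$ is the limit of $-(\kappa+\lambda_n)^2\cF_\kappa/\cF_{\kappa-1}$ as $\kappa\to-\lambda_n$. By \eqref{eq:product}, $\cF_\kappa/\cF_{\kappa-1}=\prod_{p\geq0}(1-(\lambda_p+\kappa)^{-2})$, which yields the product formula. Keeping only the factors $p=n\pm1$, we get $|a_n|^2\leq4\gamma_n\gamma_{n+1}$.

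In particular, $|a_n|$ is constant along the flow. If $a_n\neq0$, then $\gamma_{n+1}\neq0$, and \eqref{eq:shift} with $p=n+1$ shows that $b_n$ is a negative multiple of $\zeta_{n+1}$. Thus $a_n$ is a negative multiple of $\zeta_{n+1}\overline{\zeta_n}$, with the convention $\zeta_0=1$. By \eqref{eq:flowtorus}, the flow multiplies $a_n$ by $e^{it\Omega_k(\lambda_n)}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:IPtorus}]
By \eqref{eq:scaling}, we may assume that $|t|\geq2\pi$. Since $|\Omega_k'|\geq2$ on $(-\infty,-2]$, there is $\delta\in(0,\frac14]$ such that
\begin{equation}\label{eq:delta}
e^{it\Omega_k(-2-\delta)}=-e^{it\Omega_k(-2)}.
\end{equation}
Let $u=\Phi^{-1}(\sqrt2,0,0,\dots)$. Then $\lambda_0(u)=-2$ and $\lambda_n(u)=n$ for $n\geq1$. By Lemma \ref{lem:first}, $|a_0(u)|^2=\frac23$ and $a_n(u)=0$ for $n\geq1$.

We now build a small perturbation that shifts the spectrum by $-\delta$. Take the function given by Lemma \ref{lem:small} with $\eta=1/N$ and multiply it by a suitable number in $(0,1)$. By continuity of $\lambda_0$, we obtain $y_N$ with $\|y_N\|_{\dot H^{-1/2}}\leq1/N$ and $\lambda_0(y_N)=-\delta/N$. Let $g_N=f_0(y_N)$. Since
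\[
0=\la L_{y_N}1|1\ra\geq-\frac\delta N+1-|\la1|g_N\ra|^2,
\]
we have $g_N\to1$ in $L^2$. Set $v_N(x)=Ny_N(Nx)$, so that $\|v_N\|^2_{\dot H^{-1/2}}\leq1/N$. For $0\leq p<N$ and $g\in H^1_+$,
\[
L_{v_N}\big(e^{ipx}g(Nx)\big)=e^{ipx}\big((p+NL_{y_N})g\big)(Nx).
\]
Thus the first $N$ eigenvalues of $L_{v_N}$ are the numbers $p-\delta$, with eigenfunctions $e^{ipx}g_N(Nx)$, and the others are at least $N-\delta$. For fixed $p$, these eigenfunctions tend to $e^{ipx}$ in $L^2$. It follows that $L_{v_N}\to D-\delta$ in the norm resolvent sense.

Let $u_N=u+v_N$. Since $T_u$ is bounded, $L_{u_N}\to L_u-\delta$ in the norm resolvent sense. The eigenvalues are simple, so $\lambda_n(u_N)\to\lambda_n(u)-\delta$ and $a_n(u_N)\to a_n(u)$ for each $n$. Moreover,
\[
\sum_{n\geq2}|a_n(u_N)|\leq2\sum_{n\geq2}\gamma_n(u_N)=2(1-\lambda_1(u_N))\longrightarrow2\delta .
\]
Lemma \ref{lem:first} and \eqref{eq:delta} now give
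\[
\limsup_{N\to\infty}\big|\widehat{\cS^tu_N}(1)+\widehat{\cS^tu}(1)\big|\leq2\delta\leq\half .
\]
Since $|\widehat{\cS^tu}(1)|=\sqrt{2/3}$, the coefficient $\widehat{\cS^tu_N}(1)$ does not tend to $\widehat{\cS^tu}(1)$.
\end{proof}

\subsection{Threshold for the Hamiltonians \texorpdfstring{$\cH_k$}{Hk}}

\begin{proof}[Proof of Theorem \ref{thm:moments}]
Differentiating \eqref{eq:exp} gives $\nabla\cH_k=\sum_{j=1}^k\cH_{k-j}\nabla\cE_j$, where $\nabla\cE_1$ is constant. As in Proposition \ref{prop:WPtorus}, the flow $\widetilde\cS^t$ is therefore well defined on $H^\infty_{r,0}$, and is given by \eqref{eq:flowtorus} with the frequencies
\[
\widetilde\omega_n=\sum_{j=2}^k\cH_{k-j}\,\omega_n^{(j)}.
\]
Let $\ell^1_m$ be the set of nonnegative sequences $\gamma$ with $\sum n^m\gamma_n<\infty$, equipped with this weighted norm. Expanding the logarithm of \eqref{eq:product}, we find for $j\geq2$
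\[
\cE_j=\frac{\lambda_0^j}j+\sum_{n\geq1}\gamma_n\int_0^1(\lambda_n-\tau\gamma_n)^{j-1}\,d\tau .
\]
The map $\gamma\mapsto(\lambda_n-n)_n$ is linear and bounded from $\ell^1$ to $\ell^\infty$. Hence $\cE_j-\sum n^{j-1}\gamma_n$ extends continuously to $\ell^1_{j-2}$. The same holds with $\cH_j$ in place of $\cE_j$, because $\cH_j-\cE_j$ is a polynomial in $\cE_2,\dots,\cE_{j-2}$. Since $\cH_0=1$, $\cH_1=0$ and $\omega_n^{(2)}=n$, we obtain
\begin{equation}\label{eq:tildeomega}
\widetilde\omega_n=n\sum_{p\geq1}p^{k-3}\gamma_p+r_n(\gamma),\qquad r_n\text{ continuous on }\ell^1_{k-4}.
\end{equation}

If $s\geq\frac k2-2$, then $1+2s\geq k-3$, so each $\widetilde\omega_n$ is continuous on $H^s_{r,0}$. We conclude as in Proposition \ref{prop:WPtorus}.

Now let $s<\frac k2-2$ and $t\neq0$. Fix $\sigma$ with $\max(s,-\half)<\sigma<\frac k2-2$. Let $u$ be a finite gap potential with $\zeta_n(u)\neq0$ for some $n$, and put $\alpha=\pi/(n|t|)$. For large $j$, define $u_j$ by $\zeta_j(u_j)=(\alpha j^{3-k})^{1/2}$ and $\zeta_p(u_j)=\zeta_p(u)$ for $p\neq j$. Then $u_j\to u$ in $H^\sigma$, and the gaps converge in $\ell^1_{k-4}$. By \eqref{eq:tildeomega}, $\widetilde\omega_p(u_j)\to\widetilde\omega_p(u)+p\alpha$ for each $p$. Thus $\widetilde\cS^tu_j$ converges in $H^\sigma$ to a potential whose $n$-th coordinate is $-\zeta_n(\widetilde\cS^tu)$. This limit differs from $\widetilde\cS^tu$.
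\end{proof}

\section{Well-posedness threshold on the line}\label{sec:line}

Throughout this section, $\X=\R$, and
\[
d=k-2\geq1,\qquad\psi(\lambda)=(d+1)\lambda^d,\qquad V(u)=\partial_x\nabla\cE_k(u).
\]
We study the Lax operator in part \ref{sub:lax} and approximate flows in part \ref{sub:reg}. Well-posedness is proved in part \ref{sub:WP} and ill-posedness in part \ref{sub:IP}.

\subsection{The Lax operator at low regularity}\label{sub:lax}

For $\kappa\geq1$ and $f\in\cX_+$, set
\begin{equation}\label{eq:nu}
\nu_\kappa(f)^2=\int_\kappa^\infty\la(D+\vk)^{-1}f|f\ra\frac{d\vk}\vk=\frac1{2\pi}\int_0^\infty\frac{\log(1+\xi/\kappa)}\xi|\widehat f(\xi)|^2\,d\xi .
\end{equation}
Each $\nu_\kappa$ is an equivalent norm on $\cX_+$. As $\kappa\to\infty$, it decreases to zero, uniformly on compact sets. In the Fourier variable, the operator $(D+\kappa)^{-1/2}T_u(D+\kappa)^{-1/2}$ has the kernel
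\[
\frac1{2\pi}\,\frac{\widehat u(\xi-\xi')}{\sqrt{(\xi+\kappa)(\xi'+\kappa)}},\qquad\xi,\xi'>0 .
\]
As computed by Talbut \cite{Talbut}, its Hilbert-Schmidt norm is $\pi^{-1/2}\nu_\kappa(\Pi u)$ for real $u$.

We say that $\kappa\geq1$ is \emph{admissible} for $u\in\cX_r$ if $\nu_\kappa(\Pi u)\leq\half$. In that case the quadratic form $D-T_u$ on $H^{1/2}_+$ defines a self-adjoint operator $L_u$, and
\begin{equation}\label{eq:form}
\tfrac12(D+\vk)\leq L_u+\vk\leq\tfrac32(D+\vk),\qquad\vk\geq\kappa .
\end{equation}
In particular $L_u\geq-\kappa/2$. The resolvent $R_\kappa=(L_u+\kappa)^{-1}$ is bounded from $H^{-1/2}_+$ to $H^{1/2}_+$, and depends continuously on $u\in\cX_r$ in this operator norm. We write
\[
J_\kappa=\kappa R_\kappa,\qquad m_\kappa=R_\kappa\Pi u .
\]
By \eqref{eq:form}, $\|J_\kappa\|\leq2$ on $L^2_+$ and $\|m_\kappa\|_{L^2}^2\leq4\kappa^{-1}\la(D+\kappa)^{-1}\Pi u|\Pi u\ra$. As $\kappa\to\infty$, we have $J_\kappa\to1$ strongly and $m_\kappa\to0$ in $L^2$.

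If $u\in H^s_r$ with $s>-\half$, then
\begin{equation}\label{eq:elliptic}
L_u+\kappa:H^\sigma_+\to H^{\sigma-1}_+\ \text{ is an isomorphism for }\ \tfrac12\leq\sigma\leq s+1,
\end{equation}
with bounds depending only on $s,\sigma,\kappa$ and $\|u\|_{H^s}$. Indeed, for $\sigma=\half$ this is \eqref{eq:form}. One then gains regularity in steps of size $\theta$, where $0<\theta<\min(1,s+\half)$, by the standard product estimate $\|uf\|_{H^{\sigma-1}}\leq C\|u\|_{H^s}\|f\|_{H^{\sigma-\theta}}$.

Next we introduce the operators of \cite{Gerard}, also denoted $X^*$ and $I_+$ in the literature:
\[
\cK=\{f\in L^2_+:\widehat f\in H^1(0,\infty)\},\qquad\widehat{Gf}=i\partial_\xi\widehat f,\qquad If=\widehat f(0^+).
\]
The operator $G$ is closed, and $I$ is continuous for the graph norm on $\cK$. We identify elements of $L^2_+$ with holomorphic functions in the upper half-plane. For $f,g\in\cK$, $\Im z>0$ and $b\in H^1(\R)$, we have $T_bf\in\cK$, and integration by parts in $\xi$ gives
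\begin{gather}
\la Gf|g\ra-\la f|Gg\ra=-\frac i{2\pi}If\,\overline{Ig},\qquad((G-z)f)(z)=\frac{If}{2\pi i},\label{eq:green}\\
[G,T_b]f=\frac i{2\pi}(If)\,\Pi b,\qquad IT_bf=\int bf .\label{eq:GT}
\end{gather}

\begin{lem}\label{lem:comm}
Let $\kappa$ be admissible for $u\in\cX_r$, and let $g\in\cK$. Then $J_\kappa g\in\cK$ and
\[
IJ_\kappa g=Ig+\la g|m_\kappa\ra,\qquad GJ_\kappa g=J_\kappa Gg-\frac i\kappa J_\kappa^2g+\frac i{2\pi}(IJ_\kappa g)\,m_\kappa .
\]
\end{lem}

\begin{proof}
Assume first that $u\in H^\infty_r$. The operator $R^0=(D+\kappa)^{-1}$ satisfies $GR^0=R^0G-i(R^0)^2$ and $IR^0=I/\kappa$, so its norm on $\cK$ is $O(1/\kappa)$. By \eqref{eq:GT}, $T_u$ is bounded on $\cK$. For large $\kappa$, the Neumann series therefore shows that $f=J_\kappa g$ belongs to $\cK$. Applying $I$ and $G$ to $f=R^0(\kappa g+T_uf)$, we get
\[
If=Ig+\kappa^{-1}\la f|\Pi u\ra,\qquad(L_u+\kappa)Gf=\kappa Gg-if+\frac i{2\pi}(If)\Pi u .
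\]
These are the desired identities.

Substitute the first identity into the second. The lemma then says that a certain element of $L^2_+\times L^2_+\times\C$ lies in the closed subspace $\{(f,Gf,If):f\in\cK\}$. This element is analytic in $\kappa$, so the lemma holds for all admissible $\kappa$. It is also continuous in $u\in\cX_r$. We conclude by approximating $u$ by its Fourier truncations, for which $\kappa$ remains admissible.
\end{proof}

Let $\cD_u=J_\kappa^d\,\cK$. By Lemma \ref{lem:comm} and the resolvent identity, this is a subspace of $\cK$ that does not depend on the admissible number $\kappa$. It is dense in $L^2_+$ and is a core for $L_u^d$. The following lemma is the key step.

\begin{lem}\label{lem:dense}
For $u\in\cX_r$, $t\in\R$ and $\Im z>0$, the space $(G-t\psi(L_u)-z)\cD_u$ is dense in $L^2_+$.
\end{lem}

\begin{proof}
Iterating Lemma \ref{lem:comm}, we obtain
\[
GJ_\kappa^dg=J_\kappa^dGg+E_\kappa g+(Ig)e_\kappa,\qquad g\in\cK,
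\]
where $E_\kappa$ is a bounded operator on $L^2_+$ and $e_\kappa\in L^2_+$. Since $\|J_\kappa\|\leq2$ and $m_\kappa\to0$, we have $\|E_\kappa\|+\|e_\kappa\|\to0$ as $\kappa\to\infty$.

Let $h$ be orthogonal to $(G-t\psi(L_u)-z)\cD_u$, and let $h_\kappa=J_\kappa^dh$, which lies in the domain of $L_u^d$. For every $g\in\cK$,
\[
\la Gg|h_\kappa\ra=\la g|F_\kappa\ra-(Ig)\la e_\kappa|h\ra,\qquad F_\kappa:=(t\psi(L_u)+\bar z)h_\kappa-E_\kappa^*h\in L^2_+ .
\]
Taking $\widehat g\in C_c^\infty(0,\infty)$ shows that $h_\kappa\in\cK$ and $Gh_\kappa=F_\kappa$. Taking $g$ with $Ig\neq0$ and comparing with \eqref{eq:green} then gives $|Ih_\kappa|=2\pi|\la e_\kappa|h\ra|$, which tends to zero. Since $\psi(L_u)$ is self-adjoint, \eqref{eq:green} yields
\[
-\frac1{4\pi}|Ih_\kappa|^2=\Im\la Gh_\kappa|h_\kappa\ra=-(\Im z)\|h_\kappa\|^2-\Im\la E_\kappa^*h|h_\kappa\ra .
\]
Letting $\kappa\to\infty$, we get $h=0$.
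\end{proof}

\subsection{Regularized flows}\label{sub:reg}

Let $\kappa$ be admissible for $u\in H^2_r$. Set $w=1+m_\kappa$ and
\[
\beta_\kappa(u)=\la R_\kappa\Pi u|\Pi u\ra,\qquad B_\kappa=i(T_wT_{\bar w}-J_\kappa).
\]
Then $\nabla\beta_\kappa=|w|^2-1$. The operator $B_\kappa$ is skew-adjoint, and it is bounded on $L^2_+$, $H^1_+$ and $\cK$. The following identities are those of the Lax pair in \cite{KLV}, see also \cite{Sun}. We include their proof for completeness.

\begin{lem}\label{lem:laxpair}
With $V_\kappa=\partial_x\nabla\beta_\kappa$, one has $[B_\kappa,L_u]=-T_{V_\kappa}$ and $B_\kappa\Pi u=\Pi V_\kappa$. On $\cK$, one has $[G,B_\kappa]=-\kappa R_\kappa^2$ and $IB_\kappa=0$.
\end{lem}

\begin{proof}
Let $a=Dw+\kappa w-uw$. The definition of $m_\kappa$ says that $\Pi(a-\kappa)=0$. Thus $w$ and $\bar a$ have nonnegative frequencies, and $a\bar w-w\bar a=D|w|^2$. It follows that
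\[
[L_u,T_wT_{\bar w}]=T_aT_{\bar w}-T_wT_{\bar a}=T_{D|w|^2},
\]
which is the first identity. Next, $\bar a-\kappa=\Pi(\bar a-\kappa)=-T_{\bar w}\Pi u$. Hence
\[
\Pi D|w|^2=\kappa-w\bar a=T_wT_{\bar w}\Pi u-\kappa m_\kappa,
\]
which is the second one. Finally, let $g\in\cK$. By \eqref{eq:GT} and Lemma \ref{lem:comm},
\[
IT_wT_{\bar w}g=IT_{\bar w}g=IJ_\kappa g,\qquad[G,T_wT_{\bar w}]g=\frac i{2\pi}(IJ_\kappa g)m_\kappa=[G,J_\kappa]g+i\kappa R_\kappa^2g .
\]
This gives the last two identities.
\end{proof}

We approximate $\lambda^d$ by the rational function
\[
\phi_\rho(\lambda)=\lambda^d\prod_{j=1}^{d+1}\Big(1+\frac\lambda{j\rho}\Big)^{-1}=\rho^{d+1}\sum_{j=1}^{d+1}\frac{c_j}{\lambda+j\rho},
\]
where the real numbers $c_j$ do not depend on $\rho$. Define
\[
\cE^\rho=\rho^{d+1}\sum_jc_j\beta_{j\rho},\quad V^\rho=\partial_x\nabla\cE^\rho,\quad B^\rho=\rho^{d+1}\sum_jc_jB_{j\rho},\quad\psi_\rho=(\lambda\phi_\rho)' .
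\]
Lemma \ref{lem:laxpair} gives $[G,B^\rho]=-\psi_\rho(L_u)$. We have $|\psi_\rho(\lambda)|\leq C|\lambda|^d$ for $\lambda\geq-\rho/2$, and $\psi_\rho\to\psi$ locally uniformly as $\rho\to\infty$.

For $u$ in a bounded subset of $H^\infty_r$, the resolvent expansion gives
\[
m_\kappa=\sum_{l=0}^d(-1)^l\kappa^{-l-1}L_u^l\Pi u+O(\kappa^{-d-2})
\]
in every Sobolev space. Inserting this in $|w|^2-1$ and using \eqref{eq:Eline}, we get $\nabla\beta_\kappa=\sum_{l=0}^d(-1)^l\kappa^{-l-1}\nabla\cE_{l+2}+O(\kappa^{-d-2})$. The Taylor expansion of $\phi_1$ at zero shows that $\sum_jc_j(-1)^lj^{-l-1}=\delta_{ld}$ for $l\leq d$. Consequently,
\begin{equation}\label{eq:approx}
V^\rho(u)-V(u)=O(1/\rho)\ \text{ in every $H^N$, uniformly on bounded subsets of $H^\infty_r$.}
\end{equation}

\begin{lem}\label{lem:reg}
Let $u_0\in H^\infty_r$ with $\nu_\kappa(\Pi u_0)\leq\frac14$, and let $\rho\geq\kappa$. The equation $\partial_tu=V^\rho(u)$ has a unique global solution $u(t)=\cS^t_\rho u_0$ in $H^\infty_r$. There are unitary operators $U=U(t)$ on $L^2_+$, preserving $\cK$, such that
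\begin{equation}\label{eq:U}
L_{u(t)}U=UL_{u_0},\quad\Pi u(t)=U\Pi u_0,\quad GU=U(G-t\psi_\rho(L_{u_0})),\quad IU=I .
\end{equation}
The norms of $U$ on $\cX_+$ and on $H^\sigma_+$, $|\sigma|\leq\half$, are bounded in terms of $\kappa$ only. For $s>-\half$ and $\half\leq\sigma\leq s+1$, its norm on $H^\sigma_+$ is bounded in terms of $s,\sigma,\kappa$ and $\|u_0\|_{H^s}$.
\end{lem}

\begin{proof}
Let $N\geq2$. By \eqref{eq:elliptic}, $V^\rho$ is a smooth vector field on the open subset $\{\nu_\kappa(\Pi u)<\half\}$ of $H^N_r$, and it is bounded and Lipschitz on bounded subsets. Along the local solution, define $U$ by $\partial_tU=B^\rho U$ and $U(0)=1$. This equation and the one for $U^*$ can be solved in the bounded operators on $L^2_+$, $H^1_+$ and $\cK$. By Lemma \ref{lem:laxpair}, the quantities $U^*L_{u(t)}U$, $U^*\Pi u(t)$ and $IU$ are constant, and $\partial_t(U^*GU)=-\psi_\rho(L_{u_0})$. This proves \eqref{eq:U}.

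From \eqref{eq:form} and \eqref{eq:U} we get, for $\vk\geq\kappa$,
\[
\la(D+\vk)^{\pm1}Uf|Uf\ra\leq3\la(D+\vk)^{\pm1}f|f\ra .
\]
By interpolation, $U$ is bounded on $H^\sigma_+$ for $|\sigma|\leq\half$. By \eqref{eq:nu}, $\nu_\kappa(Uf)\leq\sqrt3\,\nu_\kappa(f)$. In particular, $\nu_\kappa(\Pi u(t))\leq\sqrt3/4<\half$.

Let $-\half<s\leq N$, and suppose that $U$ has been bounded on $H^\sigma_+$ for $-\half\leq\sigma\leq\sigma_0$, where $\sigma_0\geq\half$. Then $u(t)$ is bounded in $H^{s'}$ with $s'=\min(s,\sigma_0)$. By \eqref{eq:elliptic} and the identity $U=(L_{u(t)}+\kappa)^{-1}U(L_{u_0}+\kappa)$, we can replace $\sigma_0$ by $s'+1$. After finitely many steps we reach $s+1$. The choice $s=N$ shows that the solution is global in $H^N_r$, and $N$ is arbitrary.
\end{proof}

\subsection{Well-posedness in \texorpdfstring{$H^s_r(\R)$, $s>-\half$}{Hs, s>-1/2}}\label{sub:WP}

\begin{prop}\label{prop:limit}
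Let $Y$ be as in Theorem \ref{thm:main}, $u\in Y_r$ and $t\in\R$. There is a unique isometry $W=W_t(u)$ of $L^2_+$ that maps $\cD_u$ into $\cK$ and satisfies
\begin{equation}\label{eq:W}
GWf=W(G-t\psi(L_u))f,\qquad IWf=If,\qquad f\in\cD_u .
\end{equation}
It acts boundedly on $Y_+$. Define $\cS^tu\in Y_r$ by $\Pi\cS^tu=W\Pi u$. If $u_n\in H^\infty_r$ tends to $u$ in $Y$, $t_n\to t$ and $\rho_n\to\infty$, then $\cS^{t_n}_{\rho_n}u_n\to\cS^tu$ in $Y$.
\end{prop}

\begin{proof}
If $W$ satisfies \eqref{eq:W}, then \eqref{eq:green} gives
\[
\big(W(G-t\psi(L_u)-z)f\big)(z)=\frac{If}{2\pi i},\qquad f\in\cD_u,\quad\Im z>0 .
\]
By Lemma \ref{lem:dense}, this determines $(Wh)(z)$ for all $h\in L^2_+$ and all $z$. Hence $W$ is unique.

Now let $u_n,t_n,\rho_n$ be as in the statement. Fix $\kappa$ with $\nu_\kappa(\Pi u_n)\leq\frac14$ for all $n$. We may assume that $\rho_n\geq\kappa$. Let $U_n$ be the operator of Lemma \ref{lem:reg} for $(u_n,\rho_n,t_n)$. Write $J$ and $J_n$ for the operators $J_\kappa$ associated with $u$ and $u_n$.

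Take $f=J^dg\in\cD_u$ with $g\in\cK$, and set $f_n=J_n^dg$. By the continuity of the resolvent and Lemma \ref{lem:comm}, $f_n\to f$ in $H^{1/2}_+$ and in $\cK$. The functions $\psi_{\rho_n}(\lambda)\kappa^d(\lambda+\kappa)^{-d}$ are uniformly bounded on $[-\kappa/2,\infty)$ and converge locally uniformly. Since $L_{u_n}\to L_u$ in the resolvent sense, the spectral theorem gives $\psi_{\rho_n}(L_{u_n})f_n\to\psi(L_u)f$ in $L^2$. By \eqref{eq:U},
\begin{equation}\label{eq:Un}
GU_nf_n=U_n\big((G-t\psi(L_u))f+o(1)\big),\qquad IU_nf_n=If+o(1).
\end{equation}

Thus $U_nf_n$ is bounded in $\cK$, and it is bounded in $H^{1/2}_+$ by Lemma \ref{lem:reg}. The embedding of $\cK\cap H^{1/2}_+$ in $L^2_+$ is compact, by Rellich's theorem in the variable $\xi$. Hence the sequence $U_nf$ is relatively compact in $L^2_+$. Since $\cD_u$ is dense and the $U_n$ are unitary, every subsequence of $(U_n)$ has a further subsequence that converges strongly to an isometry. By \eqref{eq:Un} and the closedness of $G$, this isometry satisfies \eqref{eq:W}. This proves the existence of $W$. By uniqueness, the whole sequence $U_n$ converges strongly to $W$ on $L^2_+$.

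By Lemma \ref{lem:reg}, the $U_n$ are uniformly bounded on $Y_+$, and also on $H^{s+1}_+$ when $Y=H^s$. For $h\in H^\infty_+$, the sequence $U_nh$ therefore converges in $Y$. This is immediate if $L^2\subset Y$, and follows by interpolation otherwise. By density, $U_n$ converges strongly on $Y_+$. We conclude that $\Pi\cS^{t_n}_{\rho_n}u_n=U_n\Pi u_n\to W\Pi u$ in $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} on the line, except (ii)]
\emph{Continuity.} Let $(t_n,u_n)\to(t,u)$ in $\R\times Y_r$. By Proposition \ref{prop:limit}, we can choose $v_n\in H^\infty_r$ and $\rho_n\geq n$ such that
\[
\|v_n-u_n\|_Y+\|\cS^{t_n}_{\rho_n}v_n-\cS^{t_n}u_n\|_Y\leq1/n .
\]
The same proposition gives $\cS^{t_n}_{\rho_n}v_n\to\cS^tu$. Hence $\cS^{t_n}u_n\to\cS^tu$.

\emph{Existence of smooth solutions.} If $u_0\in H^\infty_r$, then $\cS^t_\rho u_0$ is bounded in every $H^N$, uniformly in $t$ and $\rho$, and converges there to $\cS^tu_0$. By \eqref{eq:approx}, we can pass to the limit in $\cS_\rho^tu_0=u_0+\int_0^tV^\rho(\cS^\tau_\rho u_0)\,d\tau$. Thus $t\mapsto\cS^tu_0$ belongs to $C^1(\R,H^\infty_r)$ and solves \eqref{eq:bok}.

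\emph{Uniqueness.} We use commuting flows, as in \cite{KLV}. Let $u\in C^1([-T,T],H^\infty_r)$ be a solution. Fix $\kappa$ with $\nu_\kappa(\Pi u(t))<\frac14$ for $|t|\leq T$, and let $\rho,\rho'\geq\kappa$. By \eqref{eq:U}, the flow of $V^\rho$ conserves $\cE^{\rho'}$. Hence $\{\cE^\rho,\cE^{\rho'}\}=0$, and the smooth vector fields $V^\rho$ and $V^{\rho'}$ commute on $\{\nu_\kappa(\Pi u)<\half\}\subset H^2_r$. This means that
\[
d\cS^{-t}_\rho(u(t))\big[V^{\rho'}(u(t))\big]=V^{\rho'}(\cS_\rho^{-t}u(t)).
\]
Letting $\rho'\to\infty$, we get the same identity with $V$ in place of $V^{\rho'}$. Therefore $v_\rho(t)=\cS^{-t}_\rho u(t)$ satisfies
\[
\partial_tv_\rho=V(v_\rho)-V^\rho(v_\rho).
\]
By Lemma \ref{lem:reg}, $v_\rho(t)$ stays in a bounded subset of $H^\infty_r$. By \eqref{eq:approx}, $v_\rho(t)\to u(0)$ in $H^2$ as $\rho\to\infty$. Proposition \ref{prop:limit} then gives $u(t)=\cS^t_\rho v_\rho(t)\to\cS^tu(0)$.
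\end{proof}

\subsection{Ill-posedness in \texorpdfstring{$H^s_r(\R)$, $s\leq-\half$}{Hs, s<=-1/2}}\label{sub:IP}

The next proposition completes the proof of Theorem \ref{thm:main}.

\begin{prop}
Let $t\neq0$.
\begin{enumerate}
\item[(a)] If $s<-\half$, there is a sequence in $H^\infty_r$ that converges in $H^s$ and whose image under $\cS^t$ does not.
\item[(b)] For every $\eta>0$, there is a real Schwartz function $u_0$ with $\|u_0\|_{H^{-1/2}}\leq\eta$ and $\|\cS^tu_0\|_{H^{-1/2}}\geq1/\eta$.
\end{enumerate}
\end{prop}

Part (a) is the classical argument with concentrating solitons \cite{BiagioniLinares}. In part (b), a soliton emerges from small data. We detect it by a weak limit in its moving frame, an idea that is also used in \cite{GerardHe,GGM}.

\begin{proof}
For $v\in H^\infty_r$ and an eigenvalue $\lambda$ of $L_v$, let $Z_Tf=(W_T(v)f)(\cdot-T\psi(\lambda))$. This is an isometry, and \eqref{eq:W} becomes
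\begin{equation}\label{eq:Z}
GZ_Tf=Z_T\big(G-T(\psi(L_v)-\psi(\lambda))\big)f,\qquad IZ_Tf=If,\qquad f\in\cD_v .
\end{equation}
Note that an eigenfunction belongs to $\cD_v$ as soon as it belongs to $\cK$. We write $v_\mu(x)=\mu v(\mu x)$.

(a) Take $v(x)=2/(1+x^2)$ and $f=\Pi v=i/(x+i)$. Then $L_vf=-\half f$ and $Gf=-if$. With $\lambda=-\half$, \eqref{eq:Z} gives $GZ_Tf=-iZ_Tf$ and $IZ_Tf=If$, so $Z_Tf=f$. By \eqref{eq:scaling},
\[
\cS^tv_\mu=v_\mu\big(\cdot+t\mu^d\psi(-\tfrac12)\big).
\]
As $\mu\to\infty$, $v_\mu$ tends to $2\pi\delta_0$ in $H^s$. Meanwhile $\cS^tv_\mu$ tends weakly to zero and has the same norm as $v_\mu$, so it does not converge.

(b) Let $v$ be given by Lemma \ref{lem:small}. Since $T_v$ is relatively compact with respect to $D$, the operator $L_v$ has an eigenvalue $\lambda<0$.

We first recall an argument of Wu \cite{Wu}. Let $L_vf=\lambda'f$ with $f\neq0$ and $\lambda'\neq0$. Then $(\xi-\lambda')\widehat f=\widehat{vf}$ for $\xi>0$, and $\widehat{vf}\in H^\infty(\R)$. If $\lambda'>0$, then $\widehat{vf}$ must vanish at $\lambda'$ because $\widehat f\in L^2$. In both cases $f\in\cK$. Apply Lemma \ref{lem:comm} to $f$, and take the inner product of the second identity with $f$. We find
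\[
\la f|\Pi v\ra=-\lambda'If,\qquad(If)\la\Pi v|f\ra=2\pi\|f\|^2 .
\]
Hence $\lambda'<0$. Also $I$ is injective on the eigenspace, so $\lambda'$ is simple.

It follows that the kernel of $\psi(L_v)-\psi(\lambda)$ is the eigenline of $\lambda$. Write $\Pi v=f+r$, where $f$ is the orthogonal projection of $\Pi v$ on this line. The last identity shows that $If=2\pi$. Since $\cD_v$ is a core, $r$ is a limit of vectors $r'=(\psi(L_v)-\psi(\lambda))g$ with $g\in\cD_v$. For $\widehat h\in C_c^\infty(0,\infty)$, \eqref{eq:Z} and \eqref{eq:green} give
\[
T\la Z_Tr'|h\ra=\la Z_TGg|h\ra-\la Z_Tg|Gh\ra=O(1).
\]
Therefore $Z_Tr$ tends weakly to zero as $|T|\to\infty$. On the other hand, $GZ_Tf=Z_TGf$, so $Z_Tf$ is bounded in $\cK$, and $IZ_Tf=2\pi$.

Take $T=\mu^{k-1}t$. Along some sequence $\mu\to\infty$, we conclude that $Z_T\Pi v$ converges weakly in $L^2$ to a function $\varphi\in\cK$ with $\widehat\varphi(0^+)=2\pi$. By \eqref{eq:scaling} and weak lower semicontinuity, for every $\theta>0$,
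\[
\liminf\|\cS^tv_\mu\|^2_{H^{-1/2}}=\liminf\frac1\pi\int_0^\infty\frac{|\widehat{Z_T\Pi v}(\xi)|^2}{\xi+\mu^{-1}}\,d\xi\geq\frac1\pi\int_0^\infty\frac{|\widehat\varphi(\xi)|^2}{\xi+\theta}\,d\xi .
\]
The right side tends to infinity as $\theta\to0$, because $\widehat\varphi$ is continuous and nonzero at $0^+$. Since $\|v_\mu\|_{H^{-1/2}}\leq\|v\|_{\dot H^{-1/2}}\leq\eta$, we can take $u_0=v_\mu$ for a suitable large $\mu$.
\end{proof}

\appendix
\section{Appendices}

\subsection{The Hamiltonians and the Lax operator}\label{app:gen}

We prove \eqref{eq:exp} and \eqref{eq:Eline}. All identities are between formal series in $\eps$. Let $q_+=\Pi q$, $q_-=q-q_+$ and $g=e^{q_+}$. Multiplying Nakamura's equation by $g$ gives
\begin{equation}\label{eq:g}
\eps Dg+g-\eps ug=e^{-q_-}.
\end{equation}

On the torus, we apply $\Pi$ and get $(1+\eps L_u)g=1$. Hence
\[
\sum_{k\geq0}(-\eps)^k\cH_k=\int g=\exp\int q .
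\]
Integrating Nakamura's equation gives $\int q=\eps\int u+\int(e^{-q}-1+q)$, which proves \eqref{eq:exp}.

On the line, we subtract $1$ from \eqref{eq:g} and apply $\Pi$. This gives $(1+\eps L_u)(g-1)=\eps\Pi u$, so that
\[
\sum_{k\geq2}(-\eps)^k\la L_u^{k-2}\Pi u|\Pi u\ra=\eps\int u(g-1)=\int(1-e^{-q})(g-1).
\]
In the last step we used \eqref{eq:nakamura} and the fact that the product of two elements of $L^2_+(\R)$ has zero integral. Finally,
\[
(1-e^{-q})(g-1)=(e^{-q}-1+q)+(e^{q_+}-1-q_+)-(e^{-q_-}-1+q_-).
\]
The last two brackets have zero integral for the same reason. This proves \eqref{eq:Eline}.

\subsection{The fourth Hamiltonian and its frequencies}\label{app:four}

Let $A=D\Pi=\half(D+|D|)$. From $q=-\log(1-\eps(u-Aq))$ we get
\[
q_1=u,\qquad q_2=\tfrac12u^2-Au,\qquad q_3=\tfrac13u^3-uAu-Aq_2 .
\]
The coefficient of $\eps^4$ in $e^{-q}-1+q$ is
\[
uq_3+\tfrac12q_2^2-\tfrac12u^2q_2+\tfrac1{24}u^4=uA^2u+\tfrac12(Au)^2-\tfrac12uA(u^2)-u^2Au+\tfrac14u^4 .
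\]
We have $\int(Au)^2=0$, $\int uA^2u=\half\int(\partial_xu)^2$, and $\int uA(u^2)=\int u^2Au=\half\int u^2|D|u$. This proves \eqref{eq:E4}. The gradient of \eqref{eq:E4} is the expression in parentheses in \eqref{eq:bo4}.

For $u$ with zero mean on the torus, \eqref{eq:product} and \eqref{eq:omega} give
\[
\omega_n^{(4)}=n^3-3\sum_{p\geq1}\min(p,n)^2\gamma_p+3\sum_{p,l\geq1}\min(p,l,n)\gamma_p\gamma_l .
\]
The frequencies of $\cH_4$, which are those used in \cite{Gassot}, are $\omega_n^{(4)}+n\sum_pp\gamma_p$.

The difference can be seen directly on the equation. Consider the one gap traveling wave defined by $\widehat u(0)=0$ and $\widehat u(n)=w^{|n|}$ for $n\neq0$, where $w>0$ is small. Its gap is $\gamma_1=w^2/(1-w^2)$, see \cite[Appendix B]{GK}. Up to $O(w^5)$, the first Fourier coefficients of $-\partial_{xx}u$, $uH\partial_xu$, $H(u\partial_xu)$ and $u^3$ are $w$, $3w^3$, $w^3$ and $3w^3$. Under \eqref{eq:bo4}, the first coefficient thus rotates with frequency $1-3\gamma_1+O(\gamma_1^2)$. This agrees with $\omega_1^{(4)}=1-3\gamma_1+3\gamma_1^2$, whereas the frequency of $\cH_4$ is $1-2\gamma_1+3\gamma_1^2$.

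\begin{thebibliography}{99}

\bibitem{Benjamin}
T.~B. Benjamin. Internal waves of permanent form in fluids of great depth. \emph{J. Fluid Mech.}, 29:559--592, 1967.

\bibitem{BiagioniLinares}
H.~A. Biagioni and F.~Linares. Ill-posedness for the derivative Schr\"odinger and generalized Benjamin-Ono equations. \emph{Trans. Amer. Math. Soc.}, 353, 2001.

\bibitem{BockKruskal}
T.~Bock and M.~Kruskal. A two-parameter Miura transformation of the Benjamin-Ono equation. \emph{Phys. Lett. A}, 74:173--176, 1979.

\bibitem{FengHan}
X.~Feng and X.~Han. On the Cauchy problem for the third order Benjamin-Ono equation. \emph{J. London Math. Soc.}, 53:512--528, 1996.

\bibitem{Gassot}
L.~Gassot. The third order Benjamin-Ono equation on the torus: well-posedness, traveling waves and stability. \emph{Ann. Inst. H. Poincar\'e C}, 38, 2021. We refer to the version arXiv:1912.07903 of December 2019.

\bibitem{GGM}
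L.~Gassot, P.~G\'erard, and P.~D. Miller. A proof of the soliton resolution conjecture for the Benjamin-Ono equation. arXiv:2601.10488, 2026.

\bibitem{Gerard}
P.~G\'erard. An explicit formula for the Benjamin-Ono equation. \emph{Tunisian J. Math.}, 5, 2023.

\bibitem{GerardHe}
P.~G\'erard and J.~He. An explicit formula for the Benjamin-Ono hierarchy with applications to traveling waves and zero-dispersion limits. arXiv:2604.20464, 2026.

\bibitem{GK}
P.~G\'erard and T.~Kappeler. On the integrability of the Benjamin-Ono equation on the torus. \emph{Comm. Pure Appl. Math.}, 74:1685--1747, 2021.

\bibitem{GKT}
P.~G\'erard, T.~Kappeler, and P.~Topalov. Sharp well-posedness results of the Benjamin-Ono equation in $H^s(\T,\R)$ and qualitative properties of its solutions. \emph{Acta Math.}, 231:31--88, 2023.

\bibitem{GKT2}
P.~G\'erard, T.~Kappeler, and P.~Topalov. On the analyticity of the nonlinear Fourier transform of the Benjamin-Ono equation on $\T$. arXiv:2109.08988, 2021.

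\bibitem{GerardLenzmann}
P.~G\'erard and E.~Lenzmann. The half-wave maps equation on $\T$: global well-posedness in $H^{1/2}$ and almost periodicity. arXiv:2602.20895, 2026.

\bibitem{GerardTopalov}
P.~G\'erard and P.~Topalov. On the low regularity phase space of the Benjamin-Ono equation. arXiv:2308.07829, 2023.

\bibitem{KLV}
R.~Killip, T.~Laurens, and M.~Vi\c{s}an. Sharp well-posedness for the Benjamin-Ono equation. \emph{Invent. Math.}, 236, 2024.

\bibitem{KLV2}
R.~Killip, T.~Laurens, and M.~Vi\c{s}an. Scaling-critical well-posedness for continuum Calogero-Moser models on the line. arXiv:2311.12334, 2023.

\bibitem{LPP}
F.~Linares, D.~Pilod, and G.~Ponce. Well-posedness for a higher-order Benjamin-Ono equation. \emph{J. Differential Equations}, 250:450--475, 2011.

\bibitem{Matsuno}
Y.~Matsuno. \emph{Bilinear transformation method}. Academic Press, 1984.

\bibitem{MolinetPilod}
L.~Molinet and D.~Pilod. Global well-posedness and limit behavior for a higher-order Benjamin-Ono equation. \emph{Comm. Partial Differential Equations}, 37:2050--2080, 2012.

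\bibitem{Nakamura}
A.~Nakamura. B\"acklund transform and conservation laws of the Benjamin-Ono equation. \emph{J. Phys. Soc. Japan}, 47:1335--1340, 1979.

\bibitem{NazarovSklyanin}
M.~Nazarov and E.~Sklyanin. Integrable hierarchy of the quantum Benjamin-Ono equation. \emph{SIGMA}, 9, 2013.

\bibitem{Ono}
H.~Ono. Algebraic solitary waves in stratified fluids. \emph{J. Phys. Soc. Japan}, 39:1082--1091, 1975.

\bibitem{Sun}
R.~Sun. Complete integrability of the Benjamin-Ono equation on the multi-soliton manifolds. \emph{Comm. Math. Phys.}, 383, 2021.

\bibitem{Talbut}
B.~Talbut. Low regularity conservation laws for the Benjamin-Ono equation. \emph{Math. Res. Lett.}, 28, 2021.

\bibitem{Tanaka3}
T.~Tanaka. Local well-posedness for third order Benjamin-Ono type equations on the torus. \emph{Adv. Differential Equations}, 24:555--580, 2019.

\bibitem{Tanaka4}
T.~Tanaka. Local well-posedness for fourth order Benjamin-Ono type equations. arXiv:1902.06452, 2019.

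\bibitem{Wan}
L.~Wan. On the $L^2$ well-posedness and decay estimate of third order Benjamin-Ono equation. arXiv:2208.03594, 2022.

\bibitem{Wu}
Y.~Wu. Simplicity and finiteness of discrete spectrum of the Benjamin-Ono scattering operator. \emph{SIAM J. Math. Anal.}, 48, 2016.

\end{thebibliography}

\end{document}
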